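\documentclass{amsart}

\usepackage[a4paper,hmargin=3.3cm,vmargin=3.6cm]{geometry}
\usepackage{amsfonts,amssymb,amstext}
\usepackage{mathpazo}
\usepackage{enumerate}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ncal}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Limit sets and the embedded Calabi-Yau conjecture]
{Limit sets of complete minimal surfaces and the embedded Calabi-Yau conjecture}
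\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the limit set of a complete minimal surface properly embedded in a smooth domain of $\R^3$ is a union of mean convex components of the boundary. Nothing is assumed about topology, curvature or area, and embeddedness can be replaced by completeness of the image.

This has the following applications.
\begin{itemize}
\item A smooth bounded domain whose outer boundary is not mean convex contains no complete properly embedded minimal surface. This disproves the embedded Calabi-Yau conjecture of Mart\'in, Meeks, Nadirashvili, P\'erez and Ros for arbitrary smooth bounded domains.
\item A smooth bounded domain carries a properly immersed minimal surface with complete image if and only if its outer boundary is mean convex.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the domains of $\R^3$ in which a complete minimal surface can be properly embedded. The survey \cite{MP} gives the background to this question.

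Our principal conclusion is the following (see Corollary \ref{co:bounded}).

\begin{quote}
{\bf Theorem A.} {\em Let $D\subset\R^3$ be a smooth bounded domain whose outer boundary has negative mean curvature at some point. Then $D$ contains no complete properly embedded minimal surface, of any topological type.}
\end{quote}

The outer boundary of $D$ is the boundary of the unbounded component of $\R^3-\overline D$. Mean curvature is computed with the normal pointing into $D$, so it is positive for a ball, and {\em mean convex} means that it is non-negative. For instance, Theorem A applies to a ball with a small dent.

The embedded Calabi-Yau conjecture of Mart\'in, Meeks, Nadirashvili, P\'erez and Ros \cite{FMM,MP} predicts that {\em an open surface admits complete proper minimal embeddings in every smooth bounded domain of $\R^3$ if and only if it is orientable and all its ends have infinite genus.} By Theorem A, no surface has this property, so the prediction is false.

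The conjecture was modelled on the immersed case. After the examples of Jorge and Xavier \cite{JX} and Nadirashvili \cite{N}, Mart\'in and Morales \cite{MM} found complete properly immersed minimal discs in every smooth bounded domain. Ferrer, Mart\'in and Meeks \cite{FMM} did the same for every orientable topological type. The known obstructions to embedding restrict the surface: they assume finite topology \cite{CM}, positive injectivity radius \cite{MR}, or finite genus and countably many ends \cite{MPR}. Likewise, the non-smooth domains of \cite{MMN,MaMe} exclude surfaces with annular ends. For ends of infinite genus existence has been expected, and desingularization of immersed examples has been proposed as the way to it \cite{K}.

The surfaces in \cite{MM,FMM} fit into arbitrary domains because their limit sets can be confined to a small convex part of the boundary. Embedded surfaces obey a continuation principle which forbids this (see Theorem \ref{th:main}).

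\begin{quote}
{\bf Theorem B.} {\em Let $\Sigma$ be a complete surface with bounded mean curvature and compact, possibly empty, boundary, which is properly embedded in a smooth domain $D\subset\R^3$. Then $\overline\Sigma\cap\partial D$ is a union of components of $\partial D$. If $\Sigma$ is minimal, these components are mean convex.}
\end{quote}

Thus every end of a complete minimal surface properly embedded in a ball must accumulate on the whole sphere (Corollary \ref{co:ends}).

Our argument can be compared with a construction of Alarc\'on, Fern\'andez and L\'opez \cite{AFL}. They freeze the third Weierstrass form $\phi_3$ and treat $(\phi_1,\phi_2)$ as a free solution of $\phi_1^2+\phi_2^2=-\phi_3^2$. Making this pair large on a labyrinth, they obtain a complete surface with a prescribed third coordinate, for instance one lying in a thin slab. To prove Theorem B we study the {\em top sheet} of a surface which lies just below a plane. There the third coordinate is almost frozen, but the pair $(\phi_1,\phi_2)$ is no longer free: the Laplacians of the first two coordinates are measures dominated by the Laplacian of the third. Hence the Weierstrass data differ from those of a plane by the Cauchy transform of a small measure. By Tolsa's theorem \cite{T1}, the set on which they differ substantially has small analytic capacity. It is then too small to serve as a labyrinth, and distances along the top sheet stay bounded.

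This argument only involves paths in the image of the surface. Following \cite{AL}, we call a proper immersion {\em image complete} if every divergent path in its image has infinite length. Theorems A and B hold in this larger class, and there they are sharp (see Corollary \ref{co:iff}).

\begin{quote}
{\bf Theorem C.} {\em A smooth bounded domain of $\R^3$ carries an image complete properly immersed minimal surface if and only if its outer boundary is mean convex.}
\end{quote}

For the existence part we inflate the Weierstrass data tangent to the boundary on a sequence of walls, while the normal coordinate hardly changes, and we close the periods with the deformations of \cite{AFL}. The inflation is of Riemann-Hilbert type, as in \cite{AF,ADFL}.

We do not claim that the surfaces in Theorem C are embedded. Nor do we decide the other parts of the conjecture, in which the domain may be chosen (see \cite{FMM,MPR}), beyond showing that a smooth bounded one must have mean convex outer boundary.

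Section \ref{sec:preli} collects notation and quoted results. Section \ref{sec:osc} proves the estimate on the top sheet (Lemma \ref{lem:osc}). Theorems A, B and C are derived in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:preli}

Points of $\R^3$ are written $y=(y',y_3)$. We denote by $B_r$ the open disc of radius $r$ about $0$ in $\R^2\equiv\C$, by $\B(p,r)$ an open ball in $\R^3$, by $|E|$ the area of a planar set, and by $\Hcal^1$ the Hausdorff length. The letters $c$ and $C$ stand for positive constants that may change from line to line. Mean curvature is the sum of the principal curvatures; for the graph of a function $u$ it is
\[
\Mcal u=\dv\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}.
\]

A {\em smooth domain} $D\subset\R^3$ is the interior of a connected, properly embedded $\Ccal^\infty$ three-manifold with boundary. Let $M$ be a connected surface with compact, possibly empty, boundary, and let $X:M\to D$ be a proper immersion. Its {\em limit set} is $\Lambda(X)=\overline{X(M)}\cap\partial D$.

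Measure the distance between two points of $X(M)$ by the infimum of the lengths of the paths joining them in $X(M)$. By properness, $X(M)$ is covered near each of its points by finitely many embedded discs or half-discs through that point. So this distance induces the usual, locally compact, topology.

\begin{definition}
$X$ is {\em image complete} if this distance is complete.
\end{definition}

By the Hopf-Rinow theorem for length spaces, it is equivalent that closed bounded sets be compact, or that divergent paths in $X(M)$ have infinite length. Image completeness implies completeness, and for proper embeddings the two notions agree.

\begin{definition}
Let $U\subset\R^3$ be open and $h\geq0$. An {\em $h$-set} in $U$ is a relatively closed set $Z\subset U$ given as a countable union of smooth embedded open discs, called {\em sheets}, whose mean curvature is at most $h$ in absolute value. A {\em gauge} on $Z$ is a continuous function $f:Z\to[0,\infty]$ which, on each sheet, is either identically $\infty$, or finite and $1$-Lipschitz for the intrinsic distance.
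\end{definition}

Under the dilation $y\mapsto y/r$, an $h$-set with gauge $f$ becomes an $hr$-set with gauge $f/r$.

\begin{remark}\label{rem:gauge}
Suppose that $X$ is image complete and has bounded mean curvature. Let $f$ be the distance in $X(M)$ to a base point, and put $f=\infty$ on $\partial D$. Since the sets $\{f\leq a\}$ are compact, $f$ is continuous. Hence $Z=X(M)\cup\partial D$ is an $h$-set with gauge $f$ near any given point of $\partial D$, for some $h$.
\end{remark}

\subsection{Weierstrass data}

For a conformal minimal immersion $X$ of an open Riemann surface, $\Phi=2\partial X=(\phi_1,\phi_2,\phi_3)$ is holomorphic and $\phi_1^2+\phi_2^2=-\phi_3^2$. Write the Gauss map as a quotient of holomorphic functions $u,v$ without common zeros. Then, for a nowhere vanishing holomorphic 1-form $\vartheta$,
\[
\Phi=Q(u,v)\,\vartheta,\qquad Q(u,v)=\Big(\frac{u^2-v^2}{2},\ i\,\frac{u^2+v^2}{2},\ uv\Big).
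\]
The tangent plane is determined by $[u:v]$, and $X$ is non-flat when $[u:v]$ is non-constant. By a {\em region} we mean a smoothly bounded compact subsurface of an open Riemann surface.

\begin{lemma}[\cite{AFL}]\label{lem:periods}
Let $X$ be a non-flat conformal minimal immersion of a neighborhood of a connected region $M$. There is a finite dimensional space of pairs $(g_1,g_2)$ of holomorphic functions near $M$ on which the map
\[
(g_1,g_2)\longmapsto\Big(\int_{\ell} Q(e^{g_2+g_1}u,e^{g_2-g_1}v)\,\vartheta\Big)_{\ell},
\]
where $\ell$ runs over a homology basis of $M$, is a submersion at $0$.
\end{lemma}
\begin{proof}
The function $g_1$ leaves $\phi_3$ fixed and multiplies $\phi_1\mp i\phi_2$ by $e^{\pm2g_1}$. As $\phi_1$ and $\phi_2$ are linearly independent, the derivative in $g_1$ of their periods is onto, by \cite[Claim 3.5]{AFL}. The function $g_2$ multiplies $\phi_3\not\equiv0$ by $e^{2g_2}$. The derivative in $g_2$ of the periods of $\phi_3$ is onto, by case (B) in the proof of \cite[Lemma 3.3]{AFL}.
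\end{proof}

\subsection{Analytic capacity}

Let $\gamma(K)$ be the analytic capacity of a compact set $K\subset\C$, and let $\widehat K$ be the union of $K$ with the bounded components of $\C-K$. It is classical \cite[Chapter 1]{T2} that
\begin{equation}\label{eq:gamma}
\gamma(K)\geq \big(|\widehat K|/\pi\big)^{1/2},\qquad \gamma(K)\geq\tfrac14\operatorname{diam}K'\quad\text{for every continuum }K'\subset K.
\end{equation}
For a vector valued measure $\nu$ on $\C$ with finite total variation $\|\nu\|$, put
\[
\Ccal\nu(\zeta)=\int\frac{d\nu(\omega)}{\zeta-\omega},\qquad
\Ccal_*\nu(\zeta)=\sup_{r>0}\Big|\int_{|\omega-\zeta|>r}\frac{d\nu(\omega)}{\zeta-\omega}\Big|.
\]
The next statement combines Tolsa's characterization of analytic capacity \cite{T1} with the weak type estimate for maximal singular integrals \cite{NTV}. Both are proved in \cite[Chapters 2, 4 and 6]{T2}.

\begin{theorem}\label{th:tolsa}
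There is an absolute constant $C$ with the following property. Every compact set $K\subset\C$ carries a positive measure $\sigma$ which gives mass at most $r$ to each disc of radius $r$, and satisfies
\[
\gamma(K)\leq C\sigma(K),\qquad \sigma(\{\Ccal_*\nu>t\})\leq C\|\nu\|/t\quad\text{for all $\nu$ and all $t>0$.}
\]
\end{theorem}

\begin{corollary}\label{co:cap}
If $V\subset\C$ is open and $|\Ccal\nu|\geq1$ almost everywhere on $V$, then every compact set $K$ satisfies
$\gamma(K)\leq C\big(\|\nu\|+\Hcal^1(K-V)\big)$, with $C$ absolute.
\end{corollary}
\begin{proof}
Put $\nu^*(\zeta)=\sup_r|\nu|(\zeta+B_r)/r$. Splitting $\nu$ at distance $2r$ from $\zeta$ shows that the average of $|\Ccal\nu|$ on $\zeta+B_r$ is at most
\[
\Ccal_*\nu(\zeta)+\frac Cr\,|\nu|(\zeta+\overline B_{2r})+Cr\int_{|\omega-\zeta|>2r}\frac{d|\nu|(\omega)}{|\omega-\zeta|^2}\leq \Ccal_*\nu(\zeta)+C\nu^*(\zeta).
\]
So $\Ccal_*\nu+C\nu^*\geq1$ at every point of $V$. Take $\sigma$ from Theorem \ref{th:tolsa}. Its linear growth and Vitali's covering lemma give $\sigma(\{\nu^*>t\})\leq5\|\nu\|/t$. Hence $\sigma(V)\leq C\|\nu\|$. Linear growth also gives $\sigma(K-V)\leq C\Hcal^1(K-V)$.
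\end{proof}

\section{The Oscillation Lemma}\label{sec:osc}

The aim of this section is Lemma \ref{lem:osc}, and two lemmas prepare for it. The first describes the top sheet of an $h$-set. Treating an upper height function as a viscosity subsolution is a known device; see \cite{S}. We use a Lipschitz version of it.

\begin{lemma}\label{lem:env}
Let $Z$ be an $h$-set in $\B(0,20)$ contained in $\{y_3\leq1\}$. Define its {\em envelope} by
\[
w(x)=\max\Big\{-1,\ \sup_{y\in Z}\big(y_3-|x-y'|\big)\Big\},\qquad x\in B_{10}.
\]
\begin{enumerate}[{\rm (i)}]
\item $w$ is $1$-Lipschitz, $|w|\leq 1$, and no point of $Z$ lies above its graph.
\item The set $O=\{x\;|\;w(x)>-1,\ (x,w(x))\notin Z\}$ is open, and $|\nabla w|=1$ almost everywhere on $O$.
\item $\Mcal w\geq-h$ in the sense of distributions. In particular, $\mu:=\Mcal w$ is a Radon measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) and the openness of $O$ are clear. If $w(x)>-1$, only points with $|y|\leq13$ compete in the supremum, so it is attained at some $y\in Z$. If $x\in O$, then $y'\neq x$ and $w$ grows at unit rate along the segment from $x$ towards $y'$. This gives (ii).

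Let a $\Ccal^2$ function $\varphi$ touch $w$ from above at $x$. If $w(x)=-1$, then $\varphi$ has a local minimum at $x$ and $\Mcal\varphi(x)\geq0$. Otherwise take $y$ as above, and translate a sheet through $y$ by $(x,w(x))-y$. By the definition of $w$, the translate lies below the graph of $w$. It thus touches the graph of $\varphi$ from below, and $\Mcal\varphi(x)\geq-h$. So $\Mcal w\geq-h$ in the viscosity sense.

On compact subsets and for small $s>0$, the same holds for the semiconvex functions $w_s(x)=\sup_{\tilde x}\big(w(\tilde x)-|x-\tilde x|^2/2s\big)$. By Alexandrov's theorem, $\Mcal w_s\geq-h$ pointwise almost everywhere. If we mollify $w_s$, the values of $\Mcal$ stay bounded below and converge almost everywhere to these pointwise values. Fatou's lemma gives $\Mcal w_s\geq-h$ as distributions. Finally, $\nabla w_s\to\nabla w$ boundedly and almost everywhere along any sequence $s\to0$, and (iii) follows.
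\end{proof}

The measure $\mu$ is the Laplacian of the third coordinate on the graph of $w$. It controls the other two coordinates as well.

\begin{lemma}\label{lem:var}
In the setting of Lemma \ref{lem:env}, let $Y(x)=(x,w(x))$ and let $g$ be the measurable metric induced by $Y$. Every continuous, compactly supported $\xi\in W^{1,2}(B_6,\R^3)$ satisfies
\[
\Big|\int\langle dY,d\xi\rangle_g\,dA_g\Big|\leq2\,|\mu|(B_6)\,\sup|\xi|.
\]
\end{lemma}
\begin{proof}
By mollification we may take $\xi$ smooth. The integral is then the derivative at $s=0$ of the area of $Y+s\xi$. For small $s$, this map parametrizes the graph of a Lipschitz function $\tilde w$. The difference $\tilde w-w$ has compact support in $B_6$, and $|\tilde w-w|\leq2|s|\sup|\xi|$. Convexity of the area integrand gives
\[
{\rm Area}(Y+s\xi)-{\rm Area}(Y)\geq-\int(\tilde w-w)\,d\mu\geq-2|s|\,|\mu|(B_6)\sup|\xi|.
\]
Let $s\to0$ from both sides.
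\end{proof}

\begin{lemma}\label{lem:osc}
For every $\delta\in(0,1)$ there are $\varepsilon\in(0,\delta)$ and $T>0$ with the following property. Let $Z$ be an $\varepsilon$-set in $\B(0,20)$, with gauge $f$ and envelope $w$, such that
\[
Z\subset\{y_3\leq\varepsilon\}\qquad\text{and}\qquad Z\cap\B(0,\varepsilon)\neq\emptyset.
\]
Then there is a Borel set $G\subset B_1$ satisfying
\begin{enumerate}[{\rm (a)}]
\item $|B_1-G|\leq\delta|B_1|$,
\item for each $x\in G$, the point $(x,w(x))$ belongs to $Z$, and so is the highest point of $Z$ over $x$, and
\item $f(x,w(x))$ is either identically $\infty$ on $G$, or finite with oscillation at most $T$ on $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take any sequence of pairs $(Z,f)$ satisfying the hypotheses with $\varepsilon=1/n$. It suffices to obtain the conclusion with $T=n$ for all large $n$. We omit the index $n$, and all limits refer to $n\to\infty$.

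\begin{claim}\label{cl:flat}
$w\to0$ locally uniformly on $B_{10}$, $\nabla w\to0$ in $L^2(B_6)$, and $|\mu|(B_6)\to0$.
\end{claim}
\begin{proof}
The function $v=\varepsilon-w$ is non-negative and $1$-Lipschitz, and $v(0)\leq3\varepsilon$. It satisfies $\dv(a\nabla v)\leq\varepsilon$, where $a=(1+|\nabla w|^2)^{-1/2}\in[1/\sqrt2,1]$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the zero set of any subsequential limit of $v$ is open. It is also closed and contains $0$. Hence $w\to0$.

Let $\chi\geq0$ be a cut-off function in $B_{10}$ equal to $1$ on $B_7$. Testing $\Mcal w\geq-\varepsilon$ with $\chi\cdot(w+\sup_{{\rm supp}\,\chi}|w|)$ gives $\nabla w\to0$ in $L^2(B_7)$. For the last assertion, integrate the positive measure $\mu+\varepsilon\,dx$ against a cut-off function in $B_7$ equal to $1$ on $B_6$.
\end{proof}

Extend $g|_{B_6}$ by the Euclidean metric to $\C$. Its Beltrami coefficient is supported in $\overline B_6$, has modulus at most $(\sqrt2-1)/(\sqrt2+1)$, and tends to $0$ in $L^2$. Let $z:\C\to\C$ be the inverse of the principal solution of the Beltrami equation. We use standard properties of quasiconformal maps \cite{AIM}. The maps $z$ converge locally uniformly to the identity and preserve null sets in both directions. Moreover, $|z(E)|\leq C|E|^{\alpha}$ for $E\subset B_5$, where $C$ and $\alpha>0$ do not depend on $n$.

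For large $n$, the map $X=Y\circ z:B_5\to\R^3$ is continuous, of class $W^{1,2}$, and conformal almost everywhere. Its energy is twice its area, hence uniformly bounded. Put $V=z^{-1}(O)\cap B_4$. Since $w>-1$ on $B_6$ for large $n$, we have $X(B_4-V)\subset Z$.

\begin{claim}\label{cl:cauchy}
There are measures $\nu$ with $\|\nu\|\to0$ such that $|\Ccal\nu|\geq1$ almost everywhere on $V$, for large $n$.
\end{claim}
\begin{proof}
The Dirichlet form is conformally invariant. So Lemma \ref{lem:var} shows that $\nu:=\Delta X$ is a measure on $B_5$ with $\|\nu\|\leq2|\mu|(B_6)\to0$. The Weierstrass data $\Phi=2\,\partial X/\partial\zeta$ satisfy $\partial\Phi/\partial\bar\zeta=\nu/2$. Hence $\Phi-\Ccal\nu/2\pi$ is holomorphic on $B_5$.

Now $X(\zeta)\to(\zeta,0)$ uniformly and $\Ccal\nu\to0$ in $L^1(B_5)$. So this holomorphic map converges to $\Phi_0=(1,-i,0)$ as a distribution, and therefore uniformly on $B_4$.

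Almost everywhere on $V$ the tangent plane has slope $1$. Together with $\phi_1^2+\phi_2^2=-\phi_3^2$, this gives $|\phi_3|=|\Phi|/2$. Thus
\[
|\Phi-\Phi_0|\geq|\phi_3|\geq\tfrac12\big(\sqrt2-|\Phi-\Phi_0|\big),
\]
that is, $|\Phi-\Phi_0|\geq\sqrt2/3$. The claim follows.
\end{proof}

The function $F=f\circ X$ is continuous on the compact set $S=\overline B_3-V$.

\begin{claim}\label{cl:coarea}
$\int_0^\infty\Hcal^1(S\cap\{F=\tau\})\,d\tau\leq C$, with $C$ independent of $n$.
\end{claim}
\begin{proof}
Cover $\{f<\infty\}$ by countably many compact pieces of sheets, so small that $f$ is $2$-Lipschitz on each of them for the Euclidean distance. Extend these restrictions to $2$-Lipschitz functions $f_j$ on $\R^3$. Split $S\cap\{F<\infty\}$ into disjoint Borel sets $S_j$ on which $F=f_j\circ X$. The coarea formula holds for continuous real valued Sobolev functions \cite{MSZ}. It bounds the integral by $\sum_j\int_{S_j}|\nabla(f_j\circ X)|\leq2\int_{B_3}|\nabla X|\leq C$.
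\end{proof}

Let $A=B_1-O$ and $b=\delta|B_1|/3$, and regard $f$ as a function on $A$ through $Y$.

\begin{claim}\label{cl:gap}
For large $n$, there is no $a\in\R$ such that $A\cap\{f\leq a\}$ and $A\cap\{f\geq a+n\}$ both have area at least $b$.
\end{claim}
\begin{proof}
Suppose that there is. The preimages $E_-$ and $E_+$ of these sets under $z$ lie in $S\cap B_2$. They have area at least some $b'>0$ independent of $n$. By Claim \ref{cl:coarea} there is $\tau\in(a,a+n)$ with $\Hcal^1(S\cap\{F=\tau\})\leq C/n$. Extend $\min\{F,a+n\}$ from $S$ to a continuous function $\widetilde F$ on $\overline B_3$, and let $K=\{\widetilde F=\tau\}$. Corollary \ref{co:cap} and Claim \ref{cl:cauchy} give
\begin{equation}\label{eq:small}
\gamma(K)\leq C\big(\|\nu\|+1/n\big)\to0.
\end{equation}

By \eqref{eq:gamma}, neither $E_-$ nor $E_+$ is contained in $\widehat K$ for large $n$. So each of them is joined to $\partial B_3$ by a path in $\overline B_3-K$. We have $\widetilde F<\tau$ on the first path and $\widetilde F>\tau$ on the second. Every Jordan curve in $B_3-\overline B_2$ which surrounds $B_2$ meets both paths, and hence meets $K$. By the standard separation theorem for planar compact sets, $K$ contains a continuum joining $\partial B_2$ to $\partial B_3$. Then $\gamma(K)\geq1/4$, contrary to \eqref{eq:small}.
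\end{proof}

By Lemma \ref{lem:env}(ii) and Claim \ref{cl:flat}, $|B_1-A|\leq b$ for large $n$. If $|A\cap\{f<\infty\}|\leq b$, take $G=A\cap\{f=\infty\}$. Otherwise, let $a$ be the least number with $|A\cap\{f\leq a\}|\geq b$. Then $|A\cap\{f<a\}|\leq b$, and Claim \ref{cl:gap} shows that $G=A\cap\{a\leq f<a+n\}$ is as required.
\end{proof}

\section{Main Results}\label{sec:main}

The main theorem rests on Lemma \ref{lem:osc} and on the two lemmas below. Until the end of its proof, $D$ is a smooth domain and $M$ is a connected surface with compact, possibly empty, boundary. Given a proper immersion $X:M\to D$, we write $\Sigma=X(M)$ and $\Lambda=\Lambda(X)$.

For $q\in\Lambda$, let $\Tcal_q$ be the set of all limits of sequences $(p_n-q)/r_n$ with $p_n\in\overline\Sigma$ and $r_n\to0^+$. It is a closed cone lying on the inner side of the tangent plane of $\partial D$. On any fixed ball, the distance from points of $(\overline\Sigma-q)/r$ to $\Tcal_q$ tends to $0$ uniformly as $r\to0$.

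\begin{lemma}\label{lem:tangent}
If $X$ is image complete with bounded mean curvature and $q\in\Lambda$, then $\Tcal_q$ is not contained in a closed half-plane of $T_q\partial D$.
\end{lemma}
\begin{proof}
Otherwise, choose coordinates in which $q=0$, the inner normal at $q$ is $(0,0,1)$, and $\Tcal_q\subset P=\{y_3=0,\ y_1\leq0\}$. Let $Z$, $h$ and $f$ be as in Remark \ref{rem:gauge}. Let $\delta\leq10^{-4}$ be an absolute constant to be fixed below, and take $\varepsilon$ from Lemma \ref{lem:osc}.

Choose $r_0$ so small that $hr_0\leq\varepsilon^2$ and the following hold in $\B(0,30r_0)$: Remark \ref{rem:gauge} applies, $\partial D$ is a graph of slope at most $\varepsilon/100$, and $\Sigma$ lies within $\varepsilon r_0/4$ of $P$. As $q\in\Lambda$, there is a point $p\in\Sigma$ vertically above a point $\tilde q\in\partial D$, with $|p|,|\tilde q|<\varepsilon r_0/4$. Put
\[
r_k=80^{-k}r_0,\qquad Z_k=\B(0,20)\cap (Z-\tilde q)/r_k .
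\]
We prove by induction on $k\geq0$ that
\begin{enumerate}[{\rm (i)}]
\item $Z_k\subset\{y_3\leq\varepsilon\}$, and
\item over at least a quarter of the area of $B_1$, the highest point of $Z_k$ comes from $\partial D$.
\end{enumerate}

Both hold for $k=0$ by the choice of $r_0$. Assume them for $k$. Let $w$ and $G$ be given by Lemma \ref{lem:osc} for $Z_k$, and write the rescaled $\partial D$ as the graph of a function $\beta$. By (ii), the gauge is infinite at the highest point over some point of $G$, hence over all of $G$. This means that $w=\beta$ on $G$. Since $\delta\leq10^{-4}$, the set $G$ covers more than a quarter of $B_{1/80}$. So (ii) holds for $k+1$.

On $B_1$, the function $v=w-\beta$ satisfies $0\leq v\leq2\varepsilon$. By Lemma \ref{lem:env}(iii),
\[
\dv(\mathbf A\nabla v)=\Mcal w-\Mcal\beta\geq-2\varepsilon^2,
\]
where the measurable matrix $\mathbf A$ has absolute ellipticity constants, because $|\nabla w|,|\nabla\beta|\leq1$. The local maximum principle \cite[Theorem 8.17]{GT} yields
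\[
\sup_{B_{1/4}}v\leq C\big(\|v\|_{L^2(B_1)}+\varepsilon^2\big)\leq C'\varepsilon\sqrt\delta ,
\]
with $C'$ absolute. Fix $\delta$ so that $C'\sqrt\delta\leq1/200$. Then $w\leq\varepsilon/200+\varepsilon/400<\varepsilon/80$ on $B_{1/4}$, which gives (i) for $k+1$.

For some $k$ we have $1/4\leq|p-\tilde q|/r_k<20$. The point $(p-\tilde q)/r_k$ then contradicts (i).
\end{proof}

The second lemma needs only intrinsic completeness.

\begin{lemma}\label{lem:concave}
If $X$ is complete and minimal, then $\partial D$ has non-negative mean curvature at every point of $\Lambda$.
\end{lemma}
\begin{proof}
Suppose that the mean curvature is negative at $q_0\in\Lambda$, and let $t=\dist(\cdot,\partial D)$. Near $q_0$, the Euclidean Hessian of $t$ has positive trace and has the gradient of $t$ in its kernel. Taking its trace on the tangent planes of $M$ gives $\Delta_Mt\geq c-C|\nabla_Mt|^2$. So there are small $a,R>0$ such that $\B(q_0,2R)$ misses $X(\partial M)$, and $u=e^{Ct}-1$ satisfies $\Delta_Mu\geq8a$ on the part of $M$ in this ball.

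For $q\in\partial D\cap\B(q_0,R/2)$ put $u_q=u-a|X-q|^2$, so that $\Delta_Mu_q\geq4a$. Let $\chi\geq0$ be an ambient cut-off function in $\B(q_0,2R)$, and let $s>0$. By properness, the set $\{u_q\geq s\}$ meets the support of $\chi$ in a compact part of $M$. Therefore
\begin{equation}\label{eq:area}
4a\int_{\{u_q>s\}}\chi\leq\int_M(u_q-s)_+\,\Delta_M\chi .
\end{equation}
Here $|\Delta_M\chi|$ is bounded in terms of the Euclidean Hessian of $\chi$.

Take $\chi=1$ on $\B(q_0,R)$. The integrand on the right is then supported in a fixed compact set, on which $u\geq aR^2/4$. Letting $s\to0$, we see that the part of $\{u_q>0\}$ in $\B(q_0,R)$ has area bounded independently of $q$.

For a point of $M$ whose image is close to $q_0$, the set of those $q$ for which $u_q>0$ has area at least $c\,u$. By Fubini's theorem, $u$ is integrable on the part of $M$ in some ball $\B(q_0,R')$. Inequality \eqref{eq:area} also holds with $u$ in place of $u_q$. Applying it with $\chi$ supported in $\B(q_0,R')$, we find that $M$ has finite area in $\B(q_0,R'/2)$.

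On the other hand, $X$ is complete and $q_0\in\Lambda$. So this part of $M$ contains infinitely many disjoint intrinsic balls of radius $R'/4$. Each has area at least $\pi(R'/4)^2$, by the monotonicity formula for intrinsic balls. This is a contradiction.
\end{proof}

We are ready for the main theorem, which contains Theorem B.

\begin{theorem}\label{th:main}
Let $X:M\to D$ be an image complete proper immersion with bounded mean curvature. Then $\Lambda(X)$ is a union of components of $\partial D$. If $X$ is minimal, all these components are mean convex.
\end{theorem}
\begin{proof}
The set $\Lambda$ is closed. In view of Lemma \ref{lem:concave}, we only have to show that it is open in $\partial D$. If it is not, there is a small open geodesic disc in $\partial D-\Lambda$ with a point $q\in\Lambda$ on its boundary. Choose coordinates $(x_1,x_2,x_3)$ in which $q=0$, the inner normal of $D$ at $q$ is $(0,0,1)$, and the inner conormal of the disc at $q$ is $(1,0,0)$. Consider the half-planes
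\[
P_\theta=\{(s\cos\theta,\,x_2,\,s\sin\theta)\;|\;s>0,\ x_2\in\R\},\qquad0\leq\theta\leq\pi.
\]
Since $\Lambda\subset\partial D$ misses the disc,
\begin{equation}\label{eq:Lambda}
\dist(p,\overline P_\pi)\leq C|p|^2\qquad\text{for $p\in\Lambda$ near $0$.}
\end{equation}

Let $\theta_0$ be the largest number in $[0,\pi]$ such that $\Tcal_q$ misses $P_\theta$ for all $\theta<\theta_0$. By Lemma \ref{lem:tangent}, $\theta_0<\pi$. We pass to the orthonormal coordinates
\[
y_1=x_1\cos\theta_0+x_3\sin\theta_0,\qquad y_2=x_2,\qquad y_3=x_1\sin\theta_0-x_3\cos\theta_0 .
\]
On $P_\theta$ we have $y_1=s\cos(\theta-\theta_0)$ and $y_3=-s\sin(\theta-\theta_0)$. Thus $\Tcal_q\subset\{y_3\leq0\}$, and
\begin{equation}\label{eq:below}
y_3\leq o(1)\quad\text{on }(\overline\Sigma/r)\cap\overline\B(0,4),\quad\text{as }r\to0.
\end{equation}
Let $e\in P_{\theta_0}$ be the point $y=(1,0,0)$.

\begin{claim}\label{cl:touch}
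$\dist(e,\Sigma/r)\to0$ as $r\to0$.
\end{claim}
\begin{proof}
Suppose that $\dist(e,\Sigma/r_n)\geq2a$ for some $a\in(0,1/2)$ and some sequence $r_n\to0$. We use Hopf's barrier
\[
b(y')=\exp(-\alpha|y'-e'|^2)-\exp(-\alpha),\qquad\psi(y)=y_3+\lambda b(y'),
\]
with $\alpha=2/a^2$. On $\overline B_5$, the function $b$ equals $2y_1-|y'|^2$ times a factor lying between two positive constants. Also, $\Delta b\geq c$ at the points of $\overline B_5$ where $|y'-e'|\geq a$. Fix $\lambda\in(0,a)$ so small that, for some $c_0>0$,
\begin{align}
\Mcal(-\lambda b)&\leq-c_0&&\text{on }\overline B_5\cap\{|y'-e'|\geq a\},\label{eq:super}\\
\psi(y)&\leq-c_0|y|^2&&\text{on }\overline P_\pi\cap\overline\B(0,5).\label{eq:edge}
\end{align}
The first is possible because $\Mcal(-\lambda b)=-\lambda\Delta b+O(\lambda^3)$. For the second, note that $y_1=-s\cos\theta_0$ and $y_3=-s\sin\theta_0$ on $P_\pi$. If $\theta_0\leq\pi/2$, both are non-positive. If $\theta_0>\pi/2$, then $\sin\theta_0>0$, and $y_3$ absorbs the term $C\lambda y_1$.

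We show that $\psi\leq0$ on $(\overline\Sigma/r_n)\cap\overline\B(0,4)$ for large $n$. First consider three parts of this set.
\begin{itemize}
\item On $\Lambda/r_n$, the inequality follows from \eqref{eq:Lambda} and \eqref{eq:edge}.
\item Where $|y'-e'|\leq a$, we have $|y_3|\geq a$. So $y_3\leq-a$ by \eqref{eq:below}, and $\psi<0$.
\item Where $|y|=4$, either $y_3\leq-1$, or $|y'|\geq3$ and $b\leq-c$. By \eqref{eq:below}, $\psi<0$ in both cases.
\end{itemize}
A positive maximum of $\psi$ would thus be attained at an interior point of a sheet, with $|y'-e'|>a$. There a vertical translate of the graph of $-\lambda b$ touches the sheet from above. The sheet has mean curvature $O(r_n)$, so this contradicts \eqref{eq:super}.

Fix one large $n$. Since $\psi(0)=0$, it follows that $\Tcal_q\subset\{d\psi_0\leq0\}=\{y_3+\lambda'y_1\leq0\}$, where $\lambda'=2\alpha\exp(-\alpha)\lambda>0$. Then $\Tcal_q$ misses $P_\theta$ for all $\theta<\theta_0+\arctan\lambda'$, against the choice of $\theta_0$.
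\end{proof}

Fix $a\in(0,1/20)$ so that $\overline\B(e,20a)$ is disjoint from $\overline P_\pi$. Let $\varepsilon$ and $T$ correspond to $\delta=1/10$ in Lemma \ref{lem:osc}. Put $r_k=(1-a/10)^kr_0$ and $U_k=\B(r_ke,20ar_k)$, with $r_0$ small.

By \eqref{eq:Lambda}, $U_k$ misses $\Lambda$. So $\Sigma\cap U_k$ is by itself an $h$-set in $U_k$, where $h$ bounds the mean curvature of $X$, and the function $f$ of Remark \ref{rem:gauge} is a finite gauge on it. By \eqref{eq:below} and Claim \ref{cl:touch}, Lemma \ref{lem:osc} applies to $(\Sigma\cap U_k-r_ke)/(ar_k)$ for every $k\geq0$, provided $r_0$ is small enough.

Undoing the scaling, we obtain a set $G_k$ which fills nine tenths of the disc $r_ke'+B_{ar_k}$. For $x\in G_k$, the highest point $p_k(x)$ of $\Sigma\cap U_k$ over $x$ has $|y_3|\leq ar_k$, and
\[
\operatorname{osc}_{G_k}f\circ p_k\leq Tar_k .
\]
Two consecutive discs share more than half of the area of each, so there is $x_k\in G_k\cap G_{k+1}$. The points $p_k(x_k)$ and $p_{k+1}(x_k)$ both lie in $U_k\cap U_{k+1}$. Each is therefore at least as high as the other, and they coincide. Consequently
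\[
f(p_k(x_k))\leq f(p_0(x_0))+Ta\sum_{j\geq1}r_j<\infty\qquad\text{for all }k.
\]
But $p_k(x_k)\to q$, and $f$ tends to $\infty$ at $q$. This contradiction proves the theorem.
\end{proof}

\begin{corollary}\label{co:bounded}
Let $D$ be a smooth bounded domain, and let $M$ be a connected non-compact surface with compact, possibly empty, boundary. If $X:M\to D$ is an image complete proper minimal immersion, for instance a complete proper minimal embedding, then $\Lambda(X)$ is the outer boundary of $D$, and this boundary is mean convex.
\end{corollary}
\begin{proof}
The limit set is non-empty. Any component of $\partial D$ other than the outer one has $D$ on its unbounded side. It thus has negative mean curvature at a point farthest from the origin. Now apply Theorem \ref{th:main}.
\end{proof}

As $\R^3$ contains no closed minimal surface, Theorem A follows.

\begin{corollary}\label{co:ends}
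Every end of a complete minimal surface properly embedded in a smooth bounded domain accumulates at every point of the outer boundary.
\end{corollary}
\begin{proof}
Apply Corollary \ref{co:bounded} to each representative of the end with smooth compact boundary.
\end{proof}

We turn to the converse. Let $D$ be a smooth bounded domain with mean convex outer boundary $\Gamma$, and move $\Gamma$ by mean curvature flow for a short time $t_0$. By the strong maximum principle, the mean curvature is positive for $t>0$. The evolving surfaces therefore foliate an open collar $W\subset D$ of $\Gamma$. Let $\rho:W\to(-t_0,0)$ take the value $-t$ on the surface at time $t$. This function is smooth and proper, has no critical points, and tends to $0$ at $\Gamma$.

\begin{lemma}\label{lem:wall}
For each compact interval $I\subset(-t_0,0)$ there are $d_I,C_I>0$ with the following property. Let $s\in I$ and $0<d<d_I$. Let $X$ be a non-flat conformal minimal immersion into $W$ of a neighborhood of a connected region $M$, with $\rho\circ X\leq s$ on $M$ and $\rho\circ X=s$ on $\partial M$.

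Then, for every compact set $L\subset M^\circ$ and every $\epsilon>0$, there is a non-flat conformal minimal immersion $\widehat X:M\to W$ such that
\begin{enumerate}[{\rm ({L}1)}]
\item $\widehat X$ is $\epsilon$-close to $X$ in $\Ccal^1(L)$,
\item $\rho\circ\widehat X>\rho\circ X-\epsilon$ on $M$,
\item $\rho\circ\widehat X>s+d$ on $\partial M$, and $s+d$ is a regular value of $\rho\circ\widehat X$, and
\item $|\nabla(\rho\circ\widehat X)|<C_I\sqrt d$, in the induced metric, wherever $\rho\circ\widehat X\geq s+d/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first choose tangent minimal discs, as in \cite{ADFL}. Let $\rho(p)=s$. For $\omega\in\C-\{0\}$ and Hermitian orthogonal vectors $A,B\in\C^2$, consider the piece of a plane or of Enneper's surface
\[
\xi\mapsto p+E(\xi),\qquad E(\xi)=\re\int_0^\xi\omega\,Q(A+\tau B)\,d\tau,\qquad|\xi|\leq1 .
\]
Rotations of $\R^3$ act on $\C^2$ through ${\rm SU}(2)$. So we may compute with $A=(A_1,0)$ and $B=(0,B_2)$, and then
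\[
E(\xi)=\tfrac12\big(\overline{\omega A_1^2\xi},\ \re(\omega A_1B_2\xi^2)\big)+O(|\omega||B|^2|\xi|^3)\in\C\times\R.
\]

Given $\omega$ and a small $r>0$, choose $A$ with $|\omega||A|^2=2r$ so that the disc is tangent at $p$ to the oriented surface $\{\rho=s\}$. This determines $A$ up to a unimodular factor. Then there is a unique $B$ for which the second fundamental form of the disc at $p$ is the traceless part of that of $\{\rho=s\}$, and $|B|\leq Cr|A|$. Because $\{\rho=s\}$ has positive mean curvature, Taylor's formula gives $\rho(p+E(\xi))\geq s+cr^2|\xi|^2$ for small $r$. The gradient of $\rho$ along the disc is $O(r)$. All constants depend only on $I$. Taking $r$ to be a suitable multiple of $\sqrt d$, we obtain immersed discs in $W$ on which
\begin{equation}\label{eq:discs}
\rho\geq s,\qquad\rho\geq s+2d\ \text{ for }|\xi|=1,\qquad|\nabla\rho|\leq\tfrac12C_I\sqrt d .
\end{equation}

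Write $2\partial X=Q(u,v)\vartheta$. By Ahlfors' theorem \cite{A}, there is a proper holomorphic map $\psi:M^\circ\to B_1$. It extends smoothly to $M$, with $d\psi\neq0$ on $\partial M$. Put $\omega=\psi\vartheta/d\psi$ near $\partial M$. For $P\in\partial M$, choose $A(P)$ and $B(P)$ as above for $p=X(P)$ and $\omega(P)$. This can be done continuously, since principal circle bundles over circles are trivial.

By Mergelyan's theorem, we may replace $A$ and $B$ by meromorphic maps near $M$ whose only pole is at a zero of $\psi$. The corresponding discs $X(P)+E(P,\xi)$, $P\in\partial M$, then satisfy \eqref{eq:discs} up to an error as small as we wish. For large $n$, the pair
\[
(u_n,v_n)=(u,v)+\sqrt{2n}\,\psi^n\big(A+a_n+\psi^{2n}B\big)
\]
is holomorphic on $M^\circ$. Here $a_n\to0$ are constant vectors chosen so that $u_n$ and $v_n$ have no common zero. This is possible because the excluded vectors lie on a complex curve in $\C^2$.

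On compact subsets of $M^\circ$, $(u_n,v_n)\to(u,v)$ exponentially fast. By Lemma \ref{lem:periods} and the implicit function theorem, we can multiply $u_n$ and $v_n$ by zero-free functions, exponentially close to $1$ on $M$, so that $Q(u_n,v_n)\vartheta$ has the periods of $Q(u,v)\vartheta$. Integration gives conformal minimal immersions $X_n$ of $M$. They converge to $X$ smoothly on compact subsets of $M^\circ$.

Uniformly on a fixed thin collar of $\partial M$, we have
\begin{equation}\label{eq:asym}
X_n(P)=X(P)+E(P,\xi)+o(1),\qquad\xi=\psi(P)^{2n}.
\end{equation}
To see this, expand the quadratic map $Q$ and integrate along an arc $\arg\psi={\rm const}$, from the inner edge of the collar to $P$. The period correction contributes an exponentially small term. The mixed term is $O(\sqrt n\,|\psi|^n)$ and contributes $O(n^{-1/2})$. The remaining new term is $\omega\,Q(A+a_n+\xi B)\,d\xi$, and freezing its coefficients at $P$ costs $O(1/n)$.

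Fix a small $\xi_0>0$ and let $n$ be large. Where $|\xi|\leq\xi_0$, the map $X_n$ is close to $X$. So (L2) holds there and $\rho\circ X_n<s+d/3$. Where $|\xi|\geq\xi_0$, the point $P$ is within $O(1/n)$ of $\partial M$, and $[u_n:v_n]$ is within $o(1)$ of $[A+\xi B]$. By \eqref{eq:asym}, both the position and the tangent plane of $X_n$ are then close to those of one of the discs. Hence \eqref{eq:discs} gives (L2), (L4) and the inequality in (L3). A generic small translate of $X_n$ has all the required properties.
\end{proof}

\begin{corollary}\label{co:iff}
A smooth bounded domain carries an image complete proper minimal immersion of a connected surface without boundary if and only if its outer boundary is mean convex.
\end{corollary}
\begin{proof}
Necessity is Corollary \ref{co:bounded}. For sufficiency, take one of the discs in \eqref{eq:discs}, slightly perturbed if it is flat. Cut it at a regular level $s_0$ of $\rho$ just above its center. This gives a region $M_0$ and an immersion $X_0$ to whose components Lemma \ref{lem:wall} applies.

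Split $[s_0,0)$ into a sequence of compact intervals $I$. Subdivide each $I$ into $N$ equal steps, with $N$ so large that the steps are shorter than $d_I$ and $\sqrt{N\,{\rm length}(I)}\geq C_I$. We obtain levels $s_j\nearrow0$, steps $d_j=s_{j+1}-s_j$ and constants $C_j$ such that
\begin{equation}\label{eq:sum}
\sum_j\sqrt{d_j}/C_j=\infty .
\end{equation}

Let $L_0$ be the center of the disc. Given $(M_j,X_j,L_j)$, apply Lemma \ref{lem:wall} on each component of $M_j$, with a small $\epsilon_j$, to get $X_{j+1}$. Set
\[
M_{j+1}=\{\rho\circ X_{j+1}\leq s_{j+1}\}\subset M_j^\circ,\qquad L_{j+1}=\{\rho\circ X_{j+1}\leq s_j+3d_j/4\}.
\]
If the $\epsilon_j$ decrease fast enough, then $L_j\subset L_{j+1}^\circ$, and the $X_j$ converge on $\Ncal=\bigcup_jL_j$ to a conformal minimal immersion $X:\Ncal\to W$. By (L1) and (L2), we can also arrange the following for every $j$:
\begin{itemize}
\item $\rho\circ X>\rho\circ X_{j+1}-d_j/12$ on $\Ncal$;
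\item on $L_{j+1}$, the functions $\rho\circ X$ and $\rho\circ X_{j+1}$ differ by less than $d_j/12$, and the norms of their gradients differ by less than $C_j\sqrt{d_j}$.
\end{itemize}

The first item gives $\rho\circ X>s_j+2d_j/3$ outside $L_{j+1}$, so $X:\Ncal\to D$ is proper. The second item and (L4) then give $|\nabla(\rho\circ X)|\leq2C_j\sqrt{d_j}$ on the whole preimage of the wall
\[
\{s_j+d_j/2\leq\rho\leq s_j+2d_j/3\}.
\]

A rectifiable path in $X(\Ncal)$, parametrized by length, is tangent to some sheet at almost every time. So it needs length at least $\sqrt{d_j}/(12C_j)$ to cross this wall. A divergent path crosses all but finitely many walls, and has infinite length by \eqref{eq:sum}. The restriction of $X$ to any component of $\Ncal$ is the required immersion.
\end{proof}

\end{document}
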